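\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[headings]{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fU}{\mathfrak U}\newcommand{\fV}{\mathfrak V}\newcommand{\fX}{\mathfrak X}
\newcommand{\fZ}{\mathfrak Z}\newcommand{\fF}{\mathfrak F}
\newcommand{\fa}{\mathfrak a}\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}\newcommand{\fq}{\mathfrak q}
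\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\mathrm{sm}}\newcommand{\red}{\mathrm{red}}
\newcommand{\FEt}{\mathbf{F\acute{E}t}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{corABC}[thmABC]{Corollary}
\theoremstyle{definition}
\newtheorem{defiABC}[thmABC]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Fundamental groups of proper rigid spaces]{Fundamental groups of proper rigid spaces\\ in large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
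\maketitle

\begin{quotation}
\noindent{\small{\bf Abstract} --- We prove that the full \'etale fundamental group of a smooth proper rigid space over $\bC_p$ is finitely presented, provided that $p$ exceeds a bound depending only on a bounded family containing the special fibre of a formal model. The group is then the profinite completion of the fundamental group of a compact manifold, taken from a finite list independent of $p$. The special fibre may be singular and non-projective, and there is no restriction on the degree or the wild ramification of the covers. In equal characteristic $p$ we obtain finite generation. The proof deforms the space to residue characteristic zero and uses a uniform version of almost purity to show that no cover is lost on the way.}
\end{quotation}

{\small\tableofcontents}

\section{Introduction}

A compact complex manifold has finitely presented fundamental group because it has the homotopy type of a finite complex. For a proper algebraic variety one uses curves in the variety instead, and compares these with Riemann surfaces; see \cite[X]{SGA1} for finite generation and \cite{LSS} for finite presentation.\footnote{For profinite groups, both terms are meant in the topological sense.} Neither argument applies to a smooth proper rigid space $X$ over $\bC_p$. A disc in $X$ has infinitely many covers of degree $p$, and $X$ need not contain a proper curve.

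Scholze \cite{Sch13} nevertheless proved that the \'etale cohomology of $X$ with finite coefficients is finite. Achinger, H\"ubner, Lara and Stix \cite[\S1]{AHLS} record the question, which they learned from Zavyalov, of whether $\pi_1(X)$ is finitely generated, or even finitely presented. They establish finite generation for the tame quotient of $\pi_1(X)$, and finite presentation of that quotient under a semistability hypothesis \cite[Theorems B and C]{AHLS}.

Here we treat the whole group. We answer both parts of the question for all but finitely many $p$, once the special fibre is confined to a bounded family.

\subsection*{Main results}

\begin{defiABC}
A \textbf{bounded family} is a proper morphism $\cZ\to H$ of schemes of finite type over $\bZ$. Let $K$ be a non-archimedean field with residue field $k$. A proper rigid space over $K$ has \textbf{reduction in $\cZ$} if it has a formal model whose special fibre is isomorphic to $\cZ_h$ for some $h\in H(k)$.
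\end{defiABC}

This is a condition on the special fibre alone. That fibre may be non-reduced or non-projective, and the model need not descend to a discretely valued field.

\begin{thmABC}[see \S\ref{ss:proof}]\label{thm:main}
For every bounded family $\cZ$ there are an integer $p_0$ and compact connected topological manifolds $M_1,\dots,M_r$ with the following property. Let $K$ be an algebraically closed non-archimedean field of residue characteristic $p>p_0$, and let $X$ be a connected smooth proper rigid space over $K$ with reduction in $\cZ$.
\begin{enumerate}[(a)]
\item If $K$ has characteristic zero, then $\pi_1(X)$ is isomorphic to the profinite completion $\widehat\pi_1(M_i)$ for some $i$. In particular, $\pi_1(X)$ is finitely presented.
\item If $K$ has characteristic $p$, then $\pi_1(X)$ is a quotient of some $\widehat\pi_1(M_i)$. In particular, it is finitely generated.
\end{enumerate}
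\end{thmABC}

Taking for $H$ a Hilbert scheme gives the following special case.

\begin{corABC}
Fix $n$ and a polynomial $P$. For all but finitely many primes $p$, every connected smooth proper rigid space over $\bC_p$ having a model whose special fibre embeds in $\bP^n$ with Hilbert polynomial $P$ has finitely presented fundamental group. Only finitely many groups occur, for all these $p$ together.
\end{corABC}

The quantifiers are those of the Ax--Kochen theorem \cite{AK}. Note, however, that $p_0$ is chosen before the cover. For each single $p>p_0$, Theorem~\ref{thm:main} accounts for covers of every degree, with arbitrarily deep wild ramification and arbitrary Galois group.

We do not settle the question for a given $X$ and a given $p$: the bound $p_0$ comes from generic flatness, and we do not compute it. Theorem~\ref{thm:flat} gives a sufficient condition which is valid for every $p$, and Remark~\ref{rmk:small} describes what can go wrong at the excluded primes.

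\subsection*{Proof strategy}

We first exhibit $X$ as a fibre of a proper formal scheme over a ring $R=A[[\xi_1,\dots,\xi_n]]/J$, with $A$ finitely generated over $\bZ$. The fibres of such a family are parametrised by a space $\cM$ of seminorms on $R$, which has points of many residue characteristics. Let $\cM^\sm$ be the locus of smooth fibres, and write $Z_x$ for the geometric fibre at $x$.

\begin{thmABC}[see Theorem~\ref{thm:const}]\label{thm:D}
Assume that $R$ is torsion-free, and let $G$ be a finite group. The set of $x$ for which $Z_x$ has a connected $G$-torsor is open in $\cM^\sm$. It meets the set of points of characteristic zero in a relatively closed subset, whatever their residue characteristics.
\end{thmABC}

For large $p$, each irreducible component of the $p$-adic part of $\cM$ reaches the locus $\xi=0$. Approach this locus along a disc with parameter $\tau$, and rescale the absolute values so that $|\tau|$ stays constant. Then $|p|$ tends to $1$, and the limit is a point of $\cM^\sm$ of residue characteristic zero. By Theorem~\ref{thm:D}, the fibre at this point has the same fundamental group as $X$. All of its covers are tame, and log geometry identifies the group.

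\subsection*{Uniform estimates and limits of covers}

To prove Theorem~\ref{thm:D} we must show that covers of nearby fibres converge to a cover of the limit fibre. In Section~\ref{s:est} we separate the sheets of a cover by functions whose number and norms are bounded in terms of the base and the degree. Section~\ref{s:charts} provides overconvergent charts for proper families. In Section~\ref{s:limits} we take limits of the separating functions along an ultrafilter.

Combining almost purity with a shrinking of charts follows Scholze's proof of finiteness \cite{Sch13}. The bound for the different in terms of the degree is familiar from work on covers of $p$-adic curves \cite{Lut93}. Jahnke and Kartas \cite{JK} studied finite extensions of perfectoid fields by means of ultraproducts, and the rescaled limit is modelled on Berkovich's hybrid spaces \cite{Ber09}.

\subsection*{Versal families and finite presentation}

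Section~\ref{s:versal} constructs $R$. It is a version over a base of finite type over $\bZ$ of the Conrad--Gabber method for spreading out proper rigid spaces \cite[\S13]{BMS}. Section~\ref{s:fp} finishes the proof. The manifolds $M_i$ come from Kato--Nakayama spaces, as in the Betti realisation of Achinger and Talpo \cite{AT}.

\section*{Notation and conventions}

\begin{itemize}[leftmargin=*]
\item A non-archimedean field $K$ is complete for a non-trivial real absolute value, and $K^\circ$ is its valuation ring. Formal models are flat and topologically of finite presentation over $K^\circ$.
\item $\bD^n$ is the closed unit polydisc. On an affinoid $V$, we write $\|\cdot\|$ for the supremum norm and $\cO^+(V)$ for its unit ball. For a tuple $f$ we put $|f|=\max_j|f_j|$.
\item $\FEt_X$ is the category of finite \'etale covers of $X$. Connected spaces are non-empty. We omit base points, since only isomorphism classes of groups matter.
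\end{itemize}

\section{Uniform estimates for covers of affinoids}\label{s:est}

The aim of this section is Proposition~\ref{prop:sep}. Its constants do not depend on the cover, and they depend on the ground field only through two absolute values.

\subsection{Bounded functions on tubes}

\begin{setup}\label{set:tube}
Let $L$ be an algebraically closed non-archimedean field. Let $f_1,\dots,f_m\in L^\circ\langle z_1,\dots,z_n\rangle$ and $0\neq\ep\in L^\circ$, and put
\[
T=\{z\in\bD^n_L : |f(z)|\le|\ep|\}.
\]
We assume that $T$ is non-empty.
\end{setup}

The first lemma is a case of Noether's observation that the Jacobian ideal lies in the conductor.

\begin{lem}\label{lem:cond}
For every $h\in\cO^+(T)$ there is an $F\in L^\circ\langle z,w_1,\dots,w_m\rangle$ with $\ep^mh=F(z,f/\ep)$.
\end{lem}

\begin{proof}
Let $B\subseteq\cO(T)$ be the image of $L^\circ\langle z,w\rangle$ under $w\mapsto f/\ep$. It is a model of $T$, so its special fibre has dimension $n$. By Noether normalisation over the infinite residue field, a general element of $\mathrm{GL}_{n+m}(L^\circ)$ transforms $(z,w)$ into coordinates $u_1,\dots,u_{n+m}$ such that $B$ is finite over the restricted power series ring in any $n$ of them.

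Put $g_j=\ep w_j-f_j$. The ideal of $m\times m$ minors of the Jacobian matrix of $g$ contains $\ep^m$ and is unaffected by the change of coordinates. By symmetry, it is enough to prove that $\delta h\in B$ for $\delta=\det(\partial g_j/\partial u_i)_{i>n}$.

Let $P=L^\circ\langle u_1,\dots,u_n\rangle$. Taking divided differences of the $g_j$ gives relations
\[
\sum_{i>n}c_{ji}\,(u_i\otimes1-1\otimes u_i)=0\qquad\text{in }B\otimes_PB .
\]
Thus $c=\det(c_{ji})$ annihilates the kernel of the multiplication map $\mu$, and $\mu(c)=\delta$. Write $c=\sum a_i\otimes b_i$ with $a_i,b_i\in B$.

The algebra $\cO(T)$ is finite projective over $P_L=P\otimes L$, both being regular of pure dimension $n$. Regard $\cO(T)\otimes_{P_L}\cO(T)$ as a module over its first factor. Multiplication by $c(1\otimes h)$ is the map $y\mapsto h\mu(y)c$. Computing its trace in two ways, we find
\[
\delta h=\sum a_i\Tr(b_ih).
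\]
The traces are power-bounded and hence lie in $P$.
\end{proof}

\subsection{Separating the sheets of a cover}

\begin{lem}\label{lem:trace}
Let $Y\to T$ be finite \'etale of degree $N$, and let $a\in\cO(Y)$. There is an $h\in\cO^+(Y)$ with $\|\Tr(ha)\|\ge|N!|\,\|a\|$.
\end{lem}

\begin{proof}
We may assume that $\|a\|=1$ and $N!\ne0$. Suppose that $\|\Tr(a^i)\|<|N!|$ for $1\le i\le N$. By Newton's identities, all non-leading coefficients of the characteristic polynomial of $a$ then have norm $<1$. This forces $\|a\|<1$. Hence $h=a^{i-1}$ works for some $i$.
\end{proof}

\begin{prop}\label{prop:sep}
Assume that $L$ has residue characteristic $p>0$. Let $G$ be a group of order $N$ with $N!\neq0$ in $L$, and put $C=|\ep^mN!|^{-1}$. For every $G$-torsor $Y\to T$ and every $g\neq1$ in $G$, there are $a_0,\dots,a_n,b_0,\dots,b_n\in\cO(Y)$ with
\[
\sum_{i=0}^n(a_i-ga_i)\,b_i=1,\qquad\|a_i\|\le1,\qquad\|b_i\|\le(2C)^{n+3}.
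\]
\end{prop}

\begin{proof}
Let $T_j$ and $Y_j$ be obtained from $T$ and $Y$ by adjoining $p^j$-th roots of the $z_i$. Every $a\in\cO(Y_j)$ has a unique expansion $a=\sum_\nu a_{(\nu)}z^\nu$, with $a_{(\nu)}\in\cO(Y)$ and $\nu\in(p^{-j}\bZ\cap[0,1))^n$.

\emph{Step 1: a bound for the coefficients.} We claim that
\begin{equation}\label{eq:coef}
\|a_{(\nu)}\|\le C\|a\|.
\end{equation}
The space $T_j$ is a tube as in Setup~\ref{set:tube}, with the same $m$ and $\ep$. By Lemma~\ref{lem:cond}, the coefficients of any $v\in\cO(T_j)$ therefore have norm at most $|\ep|^{-m}\|v\|$. For $h\in\cO^+(Y)$, apply this to $v=\Tr(ha)=\sum\Tr(ha_{(\nu)})z^\nu$. We obtain $\|\Tr(ha_{(\nu)})\|\le|\ep|^{-m}\|a\|$, and Lemma~\ref{lem:trace} gives \eqref{eq:coef}.

\emph{Step 2: almost purity.} Let $T_\infty$ be the preimage of $T$ in the perfectoid polydisc, and let $Y_\infty\to T_\infty$ be the pull-back of $Y$. By \cite[Theorems 6.3 and 7.9]{Sch12}, both spaces are affinoid perfectoid and $\cO^+(Y_\infty)$ is almost finite \'etale over $\cO^+(T_\infty)$. The rings $\cO(Y_j)$ embed isometrically in $\cO(Y_\infty)$, and their union is dense.

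Choose $\lambda\in L$ with $1/2\le|\lambda|<1$. Then $\lambda$ times the diagonal idempotent can be written as $\sum u_i\otimes v_i$ with $u_i,v_i\in\cO^+(Y_\infty)$. It follows that $\sum(u_i-gu_i)v_i=\lambda$, so $\max_i|u_i-gu_i|\ge|\lambda|$ at every point. This inequality persists if we replace the $u_i$ by close elements of some $\cO^+(Y_j)$. Now take all their coefficients and multiply them by $\ep^mN!$. By \eqref{eq:coef} we get $a'_1,\dots,a'_r\in\cO^+(Y)$ such that
\[
\max_i|a'_i-ga'_i|\ge|\theta|\quad\text{everywhere on }Y,\qquad\text{where }\theta=\lambda\ep^mN!.
\]

\emph{Step 3: reduction to $n+1$ functions.} The functions $a'_i-ga'_i$ define a map $Y\to\bP^{r-1}$, which extends to some formal model of $Y$. The image of its special fibre has dimension at most $n$. So there are linear forms $\ell_0,\dots,\ell_n$ over $L^\circ$ whose reductions have no common zero on this image. Put $a_i=\ell_i(a')$ and $h_i=a_i-ga_i$. Then $\max_i|h_i|=\max_i|a'_i-ga'_i|\ge|\theta|$ everywhere.

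\emph{Step 4: the functions $b_i$.} Locally on $Y_\infty$, one of the $h_i$ divides $\theta$ in $\cO^+$. Hence $\theta$ kills the cohomology sheaves of the Koszul complex of $h_0,\dots,h_n$ on $\cO^+$, and $\theta^{n+2}$ kills its hypercohomology. The higher cohomology of $\cO^+$ on $Y_\infty$ is almost zero \cite[Theorem~6.3]{Sch12}, so the hypercohomology in degree zero is almost isomorphic to $\cO^+(Y_\infty)/(h_0,\dots,h_n)$. Thus $\lambda\theta^{n+2}$ lies in the ideal $(h_0,\dots,h_n)$. In other words, $\sum h_ib'_i=1$ with $b_i'\in\cO(Y_\infty)$ of norm at most $2(2C)^{n+2}$.

By \eqref{eq:coef}, the map $a\mapsto a_{(0)}$ extends to an $\cO(Y)$-linear retraction $\cO(Y_\infty)\to\cO(Y)$ of norm at most $C$. We let $b_i$ be the image of $b'_i$.
\end{proof}

\section{Charts for proper families}\label{s:charts}

We now construct charts on which the preceding estimates hold in all fibres of a family at once. The base need not be defined over a field.

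\subsection{Overconvergent charts}

\begin{setup}\label{set:Lambda}
Let $\Lambda$ be a noetherian ring, complete with respect to a nonzerodivisor $s$, and let $S$ be the generic fibre of $\Spf\Lambda$, an affinoid adic space with ring $\Lambda[1/s]$. Let $\fZ$ be a proper $s$-adic formal $\Lambda$-scheme without $s$-torsion, with generic fibre $Z\to S$. A \textbf{geometric point} of $S$ is a homomorphism $\Lambda\to L^\circ$, with $L$ an algebraically closed non-archimedean field and $0<|s|<1$ in $L$. The fibre at such a point is denoted by $Z_L$.
\end{setup}

For rigid spaces over a field, the next result is due to L\"utkebohmert \cite{Lut90} and Temkin \cite{Tem00}. We include a proof for our base. Its first step is Goodman's argument \cite{Goo}.

\begin{prop}\label{prop:charts}
Let $\fU\subseteq\fZ$ be an affine open with generic fibre $U$. There are an affinoid open $V\subseteq Z$ containing $U$ and a closed immersion $(z_1,\dots,z_n)\colon V\to\bD^n_S$ such that all $z_i$ are topologically nilpotent on $U$.
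\end{prop}

\begin{proof}
\emph{Step 1.} We show that, after admissible blow-ups with centres outside $\fU$, there is a line bundle $\cL$ on $\fZ$ with a section $t$ such that
\begin{enumerate}[(i)]
\item $t$ divides a power of $s$, and its non-vanishing locus is $\fU$;
\item $\cL$ is ample on the reduced closure of $U_0=\fU_\red$.
\end{enumerate}
Blowing up an open ideal which defines the complement of $\fU$ gives a pair $(\cL_1,t_1)$ satisfying (i). Let $P_1$ be the reduced closure of $U_0$ in this model.

Embed $U_0$ in an affine space over $\Lambda/s$, and let $P_0$ be its projective closure, with hyperplane at infinity $D$. By \cite[Tag 081T]{Stacks}, the blow-up $P$ of $P_0$ in some ideal $\mathcal K$ cosupported in $D$ dominates $P_1$. For large $b$, the sections of $\mathcal K(bD)$ embed $P$ in a projective space, and they include the constant function $1$. Thus $P$ is embedded by functions $h_0=1,h_1,\dots,h_r\in\cO(U_0)$.

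For large $a$, the $t_1^ah_i$ extend to sections of $\cL_1^a$ on $P_1$. They generate $\cI_1\cL_1^a$ for an ideal $\cI_1\subseteq\cO_{P_1}$. The blow-up of $\cI_1$ is the closure of the graph of $(h_0:\dots:h_r)$, which is $P$. Now blow up $\fZ$ in the preimage $\cI\subseteq\cO_\fZ$ of $\cI_1$. The reduced closure of $U_0$ becomes $P$. The line bundle $\cL_2=\cI\cL_1^a$ is ample on $P$ and has the section $t_2=t_1^a$. For $b\gg0$, the pair $\cL=\cL_2^b\otimes\cL_1$, $t=t_2^bt_1$ satisfies (i) and (ii).

\emph{Step 2.} On the open formal subscheme $\fZ\setminus P$ the section $t$ is topologically nilpotent. Choose $N$ such that $s^2$ divides $t^N$ there. Let $u$ be the tautological section on the total space of $\cL^{-N}$, and let $\fV$ be the closed formal subscheme $ut^N=s$, with its $s$-torsion removed. Its generic fibre is the open subspace
\[
V=\{|s|\le|t|^N\}\subseteq Z,
\]
which contains $U$. By the choice of $N$, the formal scheme $\fV$ is empty over $\fZ\setminus P$. Hence $\fV_\red$ is closed in the total space of $\cL^{-N}|_P$, and $\cL$ is ample on it. If sections $\sigma_i$ generate $\cL^{Nj}|_P$, the functions $u^j\sigma_i$ define a proper map from $\fV_\red$ to an affine space over $\Lambda/s$. So Serre vanishing holds for $\cL$ on $\fV_\red$, and by d\'evissage on each of its thickenings in $\fV$.

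If $t$ divides $s^e$, then $\cJ=s^{e+1}t^{-1}\cL$ is an ideal of definition of $\fV$ isomorphic to $\cL$. Therefore $H^1(\fV,\cJ^a/\cJ^{a+1})=0$ for all large $a$, and $H^0(\fV,\cL^a)\to H^0(\fV_\red,\cL^a)$ is surjective for all large $a$. Take $j$ large and lift the $\sigma_i$ to $\fV$. The functions $z_i=u^j\sigma_i$ then give a proper map $\fV\to\Spf\Lambda\langle z\rangle$.

By Grothendieck's algebraisation theorem \cite[5.4.5]{EGA}, $\fV$ is the completion of a projective $\Lambda\langle z\rangle$-scheme, and $\cJ$ comes from an ample invertible ideal containing a power of $s$. After inverting $s$, the structure sheaf of this scheme is ample, so the scheme is finite over $\Lambda\langle z\rangle[1/s]$. Hence $V$ is finite over a polydisc. On $\fU$ we have $u=s/t^N$, so the $z_i$ are topologically nilpotent on $U$. To get a closed immersion, add to the $z_i$ module generators of $\cO(V)$, multiplied by a high power of $s$.
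\end{proof}

\subsection{Estimates on smooth charts}

We transfer the results of Section~\ref{s:est} to smooth affinoids by retracting a tubular neighbourhood.

\begin{prop}\label{prop:unif}
Let $V\subseteq\bD^n_S$ be a closed subspace, smooth over $S$ and defined by $f_1,\dots,f_m\in\Lambda\langle z\rangle$. There is an integer $c\ge1$ such that the following hold at every geometric point $\Lambda\to L^\circ$.
\begin{enumerate}[(a)]
\item Every $z\in\bD^n(L)$ with $|f(z)|\le|s|^c$ lies within distance $|s|^{-c}|f(z)|$ of a point of $V_L$.
\item Every $h\in\cO(V_L)$ is the restriction of an element of $L\langle z\rangle$ whose coefficients have absolute value at most $|s|^{-c}\|h\|$.
\item If $L$ has positive residue characteristic and $N!\ne0$ in $L$, then Proposition~\ref{prop:sep} holds for torsors on $V_L$ under groups of order $N$, with $C=|s^cN!|^{-1}$.
\end{enumerate}
\end{prop}

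\begin{proof}
We may assume $m\geq 1$. Let $J=(f)\subseteq\Lambda\langle z\rangle[1/s]$. By smoothness, $d\colon J/J^2\to\cO(V)^n$ has a left inverse. So there are $\delta_1,\dots,\delta_n\in J$ with $f_j-\sum_i\delta_i\,\partial_if_j\in J^2$. Choose $e$ such that
\[
s^e\delta_i\in(f)\Lambda\langle z\rangle\qquad\text{and}\qquad s^{2e}\Big(f_j-\sum_i\delta_i\,\partial_if_j\Big)\in(f)^2\Lambda\langle z\rangle .
\]
Let $T\subseteq\bD^n_L$ be the tube with $\ep=s^{2e+1}$. By Taylor's formula, the Newton map $\Phi(z)=z-\delta(z)$ satisfies on $T$
\[
|\Phi(z)-z|\le|s|^{-e}|f(z)|,\qquad|f(\Phi(z))|\le|s|^{-2e}|f(z)|^2\le|s|\,|f(z)|.
\]
Its iterates thus converge uniformly to a retraction $\rho\colon T\to V_L$ with $|\rho(z)-z|\le|s|^{-e}|f(z)|$. This proves (a) with $c=(2e+1)m$. For (b) and (c), pull back the function or the torsor along $\rho$, apply Lemma~\ref{lem:cond} or Proposition~\ref{prop:sep}, and restrict to $V_L$.
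\end{proof}

\section{Covers in families}\label{s:limits}

In this section we prove Theorem~\ref{thm:D}. Limits along ultrafilters produce large fields, so we begin by checking that enlarging the field changes nothing.

\subsection{Extension of the ground field}

\begin{lem}\label{lem:bc}
Let $K\subseteq L$ be algebraically closed non-archimedean fields, and let $X$ be smooth and proper over $K$. Then $\FEt_X\to\FEt_{X_L}$ is an equivalence.
\end{lem}

\begin{proof}
We follow the argument for schemes \cite[X, \S1]{SGA1}, and may assume that $X$ is connected. A connected cover has $H^0(\cO)=K$ and so stays connected over $L$. This gives full faithfulness.

Let $Y$ be a cover of $X_L$. Write $L^\circ$ as the union of its finitely generated $K^\circ$-subalgebras $D$. For an affine open $\Spf B$ of a model of $X$, the ring $\varinjlim_D B\widehat\otimes D$ is henselian along a pseudouniformiser, with completion $B\widehat\otimes L^\circ$. By \cite[Proposition~5.4.53]{GR}, $Y$ is therefore the fibre at an $L$-point of a cover $Y'\to X\times T$, where $T$ is a connected $K$-affinoid.

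Choose $t\in T(K)$, and let $W\to X\times T$ be the finite \'etale space of isomorphisms $Y'\simeq Y'_t\times T$. As $W\to T$ is smooth and proper, its Stein factorisation $T'\to T$ is finite \'etale. The identity of $Y'_t$ gives a point of $T'$ over which $W\to X\times T'$ has degree one. The degree is then one over the whole connected component of this point, and that component surjects onto $T$. Lifting the $L$-point to it gives $Y\simeq(Y'_t)_L$.
\end{proof}

\subsection{Limits of covers}

We work in Setup~\ref{set:Lambda} and assume that $Z\to S$ is smooth. Let $\Lambda\to L_\alpha^\circ$ be a family of geometric points with fibres $Z_\alpha$, and let $\cU$ be an ultrafilter on the index set such that $0<\lim|s|_\alpha<1$. All limits are taken along $\cU$. Put
\[
L=\{(c_\alpha):\sup|c_\alpha|<\infty\}\big/\{(c_\alpha):\lim|c_\alpha|=0\}.
\]
With the absolute value $\lim|c_\alpha|$ this is an algebraically closed non-archimedean field, and we obtain a geometric point $\Lambda\to L^\circ$. We call the class of $(c_\alpha)$ its \textbf{limit}. We write $\prod_\cU\FEt_{Z_\alpha}$ for the category of families of covers, in which objects and morphisms are defined for almost all $\alpha$.

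\begin{thm}\label{thm:limit}
There is a fully faithful functor $\FEt_{Z_L}\to\prod_\cU\FEt_{Z_\alpha}$, compatible with finite products and disjoint unions. Suppose that the $L_\alpha$ have positive residue characteristic and that $G$ is a group of order $N$ with $N!\ne0$ in $L$. Then every family of $G$-torsors on the $Z_\alpha$ comes from a $G$-torsor on $Z_L$.
\end{thm}

\begin{proof}
Cover $\fZ$ by finitely many affine opens, and choose $U_i\subseteq V_i$ as in Proposition~\ref{prop:charts}. For a non-empty set $\sigma$ of indices, let $U_\sigma\subseteq V_\sigma$ be the corresponding intersections. As $Z$ is separated over $S$, the coordinates of all the $V_i$ with $i\in\sigma$ together give a closed immersion $z$ of $V_\sigma$ into a polydisc. They are topologically nilpotent on $U_\sigma$.

\emph{Step 1: bounded families of functions.} For $W$ equal to $U_\sigma$ or $V_\sigma$, put
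\[
\cB(W)=\Big\{h\in\prod\nolimits_\cU\cO(W_\alpha):\lim\|h_\alpha\|<\infty\Big\},
\]
and let $\overline\cB(W)$ be its quotient by the ideal of $h$ with $\lim\|h_\alpha\|=0$. Newton's method in the Banach algebras $\cO(W_\alpha)$ shows that this ideal is henselian. Hence $\cB(W)$ and $\overline\cB(W)$ have the same finite \'etale algebras \cite[Tags 09XI, 09ZS]{Stacks}.

A finite \'etale $\cB(W)$-algebra $E$ is given by finitely many equations, so it defines finite \'etale $\cO(W_\alpha)$-algebras $E_\alpha$ for almost all $\alpha$. We claim that $E\mapsto(E_\alpha)$ is fully faithful. As $E$ is projective, it injects into $\prod_\cU E_\alpha$. Morphisms of covers are described by idempotents through their graphs, so it suffices to see that every family $e$ of idempotents lies in $E$. There are $a_i,b_i\in E$ such that $e=\sum a_i\Tr(b_ie)$ in every base change of $E$. The $b_i$ are integral over $\cB(W)$ and so have bounded norms, and $\|e_\alpha\|\le1$. Thus $\Tr(b_ie)\in\cB(W)$, which proves the claim.

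Let $\cD_V$ be the category of gluing data for finite \'etale algebras over the rings $\overline\cB(V_\sigma)$, and define $\cD_U$ likewise. Both embed fully faithfully into $\prod_\cU\FEt_{Z_\alpha}$, compatibly with restriction. In particular, the restriction functor $\cD_V\to\cD_U$ is fully faithful.

\emph{Step 2: limits of functions.} We construct ring homomorphisms
\begin{equation}\label{eq:sandwich}
\cO(V_{\sigma,L})\xrightarrow{\ \iota_V\ }\overline\cB(V_\sigma)\xrightarrow{\ \mu\ }\cO(U_{\sigma,L})\xrightarrow{\ \iota_U\ }\overline\cB(U_\sigma),
\end{equation}
compatible with enlarging $\sigma$, such that $\mu\iota_V$ and $\iota_U\mu$ are the restriction maps. The ring $\overline\cB(W)$ is a Banach $L$-algebra and receives a continuous map from $\cO(W)$. This defines $\iota_V$ and $\iota_U$.

Let $h\in\cB(V_\sigma)$. By Proposition~\ref{prop:unif}(b) we can write $h_\alpha=\sum c_{\nu,\alpha}z^\nu$ with coefficients bounded uniformly in $\nu$ and almost all $\alpha$. Let $c_\nu\in L$ be the limits, and put $\mu(h)=\sum c_\nu z^\nu$. This series converges on $U_{\sigma,L}$. By Proposition~\ref{prop:unif}(a), every $\zeta\in U_{\sigma,L}(L)$ is the coordinatewise limit of points $\zeta_\alpha\in V_{\sigma,\alpha}(L_\alpha)$. Since $|z(\zeta)|<1$, we have for any such choice
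\[
\mu(h)(\zeta)=\lim h_\alpha(\zeta_\alpha).
\]
As $U_{\sigma,L}$ is reduced, this formula shows that $\mu$ is well defined, continuous, multiplicative and compatible with enlarging $\sigma$. The map $\mu\iota_V$ is $L$-linear and preserves the coordinates, so it is restriction. Finally, there is an $r<1$ with $|z|\le r$ on $U_{\sigma,\alpha}$ for almost all $\alpha$. The series for the $h_\alpha$ therefore converge there uniformly in $\alpha$, and $\iota_U\mu$ is restriction too.

From \eqref{eq:sandwich} we get functors
\[
\FEt_{Z_L}\xrightarrow{\ \iota_V\ }\cD_V\xrightarrow{\ \mu\ }\FEt_{Z_L}\xrightarrow{\ \iota_U\ }\cD_U .
\]
Here $\mu\iota_V$ is isomorphic to the identity, and $\iota_U\mu$ is fully faithful by Step~1. So $\mu$ is faithful and $\iota_V$ is fully faithful. An object $E$ of $\cD_V$ has the same restriction to $\cD_U$ as $\iota_V\mu(E)$, so the two are isomorphic. Thus $\iota_V$ is an equivalence, and the first assertion follows.

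\emph{Step 3: torsors.} Let $Y_\alpha\to Z_\alpha$ be $G$-torsors, and let $E_\sigma$ be the ring of bounded families of functions on the $Y_\alpha|_{V_{\sigma,\alpha}}$, defined as in Step~1. Then $E_\sigma^G=\cB(V_\sigma)$. We have $\lim|s^cN!|_\alpha>0$ by hypothesis. Proposition~\ref{prop:unif}(c) therefore shows that, for each $g\ne1$, the elements $a-ga$ generate the unit ideal of $E_\sigma$. By \cite[Theorem~1.3]{CHR}, $E_\sigma$ is a $G$-torsor over $\cB(V_\sigma)$. Equivariant maps of torsors are isomorphisms, so the $E_\sigma$ form an object of $\cD_V$ which induces $(Y_\alpha)$. Its image under $\mu$ is the required torsor.
\end{proof}

\subsection{Local constancy}

\begin{setup}\label{set:R}
Let $R$ be a noetherian ring without $\bZ$-torsion, complete with respect to an ideal $I$ such that $R/I$ is finitely generated over $\bZ$. Let $\fZ$ be a proper flat $I$-adic formal $R$-scheme with fibres of pure dimension $d$.

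Let $\cM$ be the set of multiplicative non-archimedean seminorms $|\cdot|_x\colon R\to[0,1]$ with $0<\max_{a\in I}|a|_x<1$, endowed with the topology of pointwise convergence. It is stable under \textbf{rescaling} $|\cdot|\mapsto|\cdot|^c$ for $c>0$. The \textbf{characteristic} and \textbf{residue characteristic} of $x$ are those of its completed residue field. We write $Z_x$ for the rigid generic fibre of $\fZ$ over a completed algebraic closure of that field, and $\cM^\sm$ for the set of $x$ with $Z_x$ smooth.
\end{setup}

\begin{lem}\label{lem:M}
In Setup~\ref{set:R} the following hold.
\begin{enumerate}[(a)]
\item Let $O\subseteq\cM$ be an open neighbourhood of $x$ which is stable under rescaling. There is a rational subset $S$ of $\Spa(R,R)$, of the form considered in Setup~\ref{set:Lambda}, such that the points of $\cM$ lying in $S$ form a neighbourhood of $x$ inside $O$.
\item Every such $O$ contains a point of mixed characteristic.
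\item There is an ideal $\fd\subseteq R$ with $\cM^\sm=\cM\setminus V(\fd)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose $s\in I$ with $|s|_x$ maximal. Normalising seminorms by their value at $s$, we see that $O$ contains a set defined by $|s|\ne0$ and finitely many inequalities of the forms $|a|^i\le|s|^j$ and $|s|^j\le|a|^i$, all strict at $x$. We add the inequalities $|a|^2\le|s|$ for generators $a$ of $I$. Together they define a rational subset $S$. We let $\Lambda$ be the $s$-adic completion of the $R$-algebra generated by the corresponding fractions.

(b) The ring $\Lambda[1/s]$ is flat over $R$, so $\Lambda$ has no $\bZ$-torsion. Let $\fq\subseteq\mathfrak m$ be a minimal and a maximal prime of $\Lambda$. Then $\fq$ contains neither $s$ nor a prime number. The ideal $\mathfrak m$ contains both, since $\Lambda/s$ is finitely generated over $\bZ$. A discrete valuation ring dominating $(\Lambda/\fq)_{\mathfrak m}$ \cite[Tag 00PH]{Stacks} gives the desired point.

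(c) Let $\fF\subseteq\fZ$ be defined by the $d$-th Fitting ideal of $\Omega^1_{\fZ/R}$. Then $Z_x$ is smooth if and only if the fibre of $\fF$ at $x$ is empty. By the proper mapping theorem for rigid spaces over a noetherian formal base (see \cite[\S\S4.7--4.8]{Abb} or \cite[II.7.5]{FK}), the points with non-empty fibre are those in the support of the finite $R$-module $H^0(\fF,\cO)$. Take for $\fd$ its annihilator.
\end{proof}

\begin{thm}\label{thm:const}
In Setup~\ref{set:R}, let $G$ be a finite group and let $\Omega_G$ be the set of $x\in\cM^\sm$ such that $Z_x$ has a connected $G$-torsor. Let $\cM^\sm_\bQ\subseteq\cM^\sm$ be the set of points of characteristic zero.
\begin{enumerate}[(a)]
\item $\Omega_G$ is open in $\cM^\sm$.
\item $\Omega_G\cap\cM^\sm_\bQ$ is closed in $\cM^\sm_\bQ$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $x\in\cM^\sm$, and choose $S$ as in Lemma~\ref{lem:M}(a) for $O=\cM^\sm$. The induced family over $S$ is flat with smooth fibres, hence smooth. Consider points $x_\alpha$ of $\cM$ in $S$ which converge to $x$ along an ultrafilter. Theorem~\ref{thm:limit} applies to them, and the limit $R\to L^\circ$ induces the seminorm $x$. By Lemma~\ref{lem:bc}, we may identify $\FEt_{Z_L}$ with $\FEt_{Z_x}$. A cover is connected precisely if it has exactly two maps to the trivial double cover. So the functor of Theorem~\ref{thm:limit} preserves and reflects connectedness.

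(a) If $x\in\Omega_G$, it follows that almost all $x_\alpha$ lie in $\Omega_G$. Hence $x$ is not in the closure of the complement.

(b) Let $x\in\cM^\sm_\bQ$ lie in the closure of $\Omega_G$. The set $\Omega_G$ is open and stable under rescaling, so its points of mixed characteristic are dense in it by Lemma~\ref{lem:M}(b). We may thus choose the $x_\alpha$ in $\Omega_G$ and of mixed characteristic. The field $L$ has characteristic zero. By Theorem~\ref{thm:limit}, connected $G$-torsors on the $Z_{x_\alpha}$ come from a connected $G$-torsor on $Z_x$.
\end{proof}

\section{Versal families over the integers}\label{s:versal}

We run Schlessinger's construction of a hull \cite{Schl} over a finitely generated ring. This yields one formal family which serves almost all primes at once.

\subsection{A relative hull}

\begin{prop}\label{prop:hull}
Let $A$ be a noetherian domain and $\cZ$ a proper $A$-scheme. After inverting a non-zero element of $A$, there are a ring $R=A[[\xi_1,\dots,\xi_n]]/J$ with $J\subseteq I=(\xi_1,\dots,\xi_n)$ and a proper flat $I$-adic formal $R$-scheme $\fZ$ lifting $\cZ$ such that:
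\begin{enumerate}[(a)]
\item each $I^qR/I^{q+1}R$ is flat over $A$;
\item if $K$ is a non-archimedean field with residue field $k$, if $A\to K^\circ$ is a homomorphism, and if $\fX$ is a formal model over $K^\circ$ with $\fX_k\simeq\cZ\otimes_Ak$, then $\fX$ is the pull-back of $\fZ$ along a continuous $A$-algebra map $R\to K^\circ$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\cZ$ is flat. For an $A$-module $M$ put $E^i(M)=\Ext^i(\mathbb L_{\cZ/A},\cO_\cZ\otimes_AM)$. For $i\le2$ these functors are computed by a perfect complex of $A$-modules \cite[Tag 08IF]{Stacks}. After localising $A$, we may therefore assume that $E^i=E^i(A)$ is finite free and that $E^i(M)=E^i\otimes M$, for $i=1,2$.

We recall the obstruction theory of \cite[III.2]{Ill}. Let $Q$ be an $A$-algebra, $\fn$ a nilpotent ideal, and $M\subseteq\fn$ an ideal with $\fn M=0$. By a deformation over $Q$ we mean a flat lifting of $\cZ\otimes_AQ/\fn$. A deformation over $Q/M$ has a functorial obstruction in $E^2\otimes M$ to lifting to $Q$. If this vanishes, the liftings form a torsor under $E^1\otimes M$.

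\emph{Construction.} Let $P=A[[\xi_1,\dots,\xi_n]]$, with $I/I^2$ dual to $E^1$. Put $J_1=I^2$, and let $\cZ_1$ be the deformation over $P/J_1$ given by the identity of $E^1$. Given $\cZ_q$ over $P/J_q$, let $o_q\in E^2\otimes(J_q/IJ_q)$ be the obstruction to lifting it to $P/IJ_q$. Let $J_{q+1}/IJ_q$ be the span of the coordinates of $o_q$. Thus $J_{q+1}$ is the smallest ideal between $IJ_q$ and $J_q$ modulo which $\cZ_q$ lifts. Choose a lifting $\cZ_{q+1}$.

We have $J_q=J_{q+1}+I^{q+1}$. This is clear for $q=1$. If it holds for $q-1$, then $J_{q+1}+I^{q+1}$ lies between $IJ_{q-1}$ and $J_q$, and $\cZ_{q-1}$ lifts modulo this ideal; by minimality it equals $J_q$. Consequently $R=\varprojlim P/J_q$ is a quotient of $P$ with $R/I^{q+1}R=P/J_q$, and the $\cZ_q$ define $\fZ$.

\emph{Versality.} Let $\cY$ be a deformation over $Q$, and suppose that its reduction modulo $M$ is identified with the pull-back of $\fZ$ along $\psi\colon R\to Q/M$, where $\psi(I)\subseteq\fn/M$. Choose $q$ with $\fn^{q+1}=0$, and lift $\psi$ to $\tilde\psi\colon P\to Q$. Then $\tilde\psi(J_q)\subseteq M$ and $\tilde\psi(IJ_q)=0$. The image of $o_q$ in $E^2\otimes M$ vanishes, because the lifting $\cY$ exists. So $\tilde\psi$ kills $J_{q+1}$ and factors through $R$.

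The liftings $\cY$ and $\tilde\psi^*\fZ$ differ by an element of $E^1\otimes M=\Hom_A(I/I^2,M)$. Changing the $\tilde\psi(\xi_i)$ by this element does not affect $\tilde\psi$ on $I^2\supseteq J$, and makes the two liftings isomorphic. Thus both $\psi$ and the given identification lift to $Q$.

\emph{Proof of (b).} By finite presentation, the isomorphism $\fX_k\simeq\cZ\otimes k$ is defined over $K^\circ/\varpi$ for some pseudouniformiser $\varpi$. Apply versality successively to $Q=K^\circ/\varpi^{j+1}$, $\fn=(\varpi)$ and $M=(\varpi^j)$, and pass to the limit.

\emph{Proof of (a).} The graded ring $\bigoplus I^qR/I^{q+1}R$ is a finitely generated $A$-algebra. By generic flatness it becomes flat after inverting some $a\ne0$. Replace $A$ by $A[1/a]$ and $R$ by the $I$-adic completion of $R[1/a]$. This preserves (b).
\end{proof}

\section{Finite generation and finite presentation}\label{s:fp}

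We first describe the fundamental group in residue characteristic zero. We then show that condition (a) of Proposition~\ref{prop:hull}, which is normal flatness in Hironaka's sense, joins every smooth fibre of characteristic zero to one of residue characteristic zero.

\subsection{Residue characteristic zero}

The following statement combines known results; compare \cite{AT} and \cite[\S5.5]{AHLS}.

\begin{prop}\label{prop:zero}
Let $X$ be a geometrically connected smooth proper rigid space over $\bC(\!(t)\!)$. Its geometric fundamental group is isomorphic to $\widehat\pi_1(M)$ for a compact connected topological manifold $M$.
\end{prop}

\begin{proof}
By \cite{Tem18}, $X$ has a regular proper formal model whose special fibre $X_0=\{t=0\}$ is supported on a divisor with simple normal crossings. With the induced log structure, $X_0$ is proper, log smooth, exact and vertical over the standard log point. Apply Abhyankar's lemma to the spectra of the affine pieces of the model, and use that finite Kummer \'etale covers lift uniquely from the special fibre. This identifies $\FEt_X$ with the category of finite Kummer \'etale covers of $X_0$. By \cite{CSST} and \cite[Theorem~4.3]{AT}, $\pi_1(X)$ is therefore the profinite completion of the fundamental group of the Kato--Nakayama space $X_0^{\log}$. The map $X_0^{\log}\to S^1$ induces the projection of $\pi_1(X)$ onto the absolute Galois group $\widehat\bZ$ of $\bC(\!(t)\!)$.

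By \cite[Theorems 3.5 and 5.1]{NO}, $X_0^{\log}\to S^1$ is a fibre bundle whose fibre $M$ is a compact manifold. It is connected, because $\pi_1(X)\to\widehat\bZ$ is surjective. So $\pi_1(X_0^{\log})=\pi_1(M)\rtimes\bZ$. As $\pi_1(M)$ is finitely generated, its characteristic subgroups of finite index are cofinal, and $\pi_1(X)=\widehat\pi_1(M)\rtimes\widehat\bZ$. The geometric fundamental group is the kernel of the projection to $\widehat\bZ$ \cite[Proposition~2.13]{dJb}.
\end{proof}

\subsection{Normally flat families}

Let $\cO$ be a complete discrete valuation ring and $D$ a quotient of a ring $\cO\langle y_1,\dots,y_a\rangle[[\xi_1,\dots,\xi_b]]$. We write $\cS(D)$ for the generic fibre of $\Spf D$ as a Berkovich space. Its points are the continuous multiplicative seminorms on $D$ which are bounded by $1$ and extend the absolute value of $\cO$.

\begin{lem}\label{lem:conn}
Let $\fa\subseteq D$ be an ideal. If $D$ is an $\cO$-flat domain and $\fa\neq0$, then $\cS(D)\setminus V(\fa)$ is connected and dense in $\cS(D)$. In general, $\cS(D)\setminus V(\fa)$ is a finite union of connected sets, each containing a classical point.
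\end{lem}

\begin{proof}
The second assertion follows from the first by passing to the minimal primes of $D$. For the first, we may replace $D$ by its normalisation, which is finite because $D$ is excellent. Then $\cS(D)$ is normal and connected, and $\fa$ does not vanish identically on it; see \cite[Lemmas 7.1.9 and 7.3.5]{dJa} and \cite[Theorem~2.3.1]{Con}. A proper Zariski closed subset of a connected normal analytic space is nowhere dense and has connected complement \cite[\S3.3]{Ber90}.
\end{proof}

The next theorem places no condition on the residue characteristic.

\begin{thm}\label{thm:flat}
Let $A$ be a finitely generated ring without $\bZ$-torsion. Let $R=A[[\xi_1,\dots,\xi_n]]/J$ with $J\subseteq I=(\xi_1,\dots,\xi_n)$, and assume that each $I^qR/I^{q+1}R$ is flat over $A$. Let $\fZ$ be a proper flat $I$-adic formal $R$-scheme with fibres of pure dimension $d$. Then there are compact connected manifolds $M_1,\dots,M_r$ with the following property.

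Let $K$ be an algebraically closed non-archimedean field, and let $\phi\colon R\to K^\circ$ be a continuous homomorphism such that the generic fibre $X$ of $\phi^*\fZ$ is smooth and connected. Then $\pi_1(X)$ is a quotient of some $\widehat\pi_1(M_i)$, and it is isomorphic to some $\widehat\pi_1(M_i)$ if $K$ has characteristic zero.
\end{thm}

\begin{proof}
We add one more variable to $R$ and let $\phi$ send it to a pseudouniformiser. This ensures that $\phi(I)\neq0$. The ring $R$ has no $\bZ$-torsion, so we are in Setup~\ref{set:R}, and $\phi$ defines a point $x\in\cM^\sm$. By Lemma~\ref{lem:bc}, $\pi_1(X)=\pi_1(Z_x)$. Let $\fd$ be as in Lemma~\ref{lem:M}(c), and put $\fa=I\fd$.

\emph{Step 1: finitely many reference points.} Take $\cO=\bQ[[t]]$ and $D_0=(A\otimes\bQ)[[\xi,t]]/(J)$. Restriction of seminorms gives a continuous map
\[
\cS(D_0)\setminus V(\fa)\longrightarrow\cM^\sm_\bQ .
\]
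Every point of $\cM^\sm$ of residue characteristic zero is in its image. Indeed, such a seminorm extends to $(A\otimes\bQ)[[\xi]]/(J)$ by continuity, and then to $D_0$ as a Gauss norm in $t$. By Lemma~\ref{lem:conn}, there are finitely many points $y_i\in\cM^\sm_\bQ$, images of classical points, such that every point of residue characteristic zero lies in the same connected component of $\cM^\sm_\bQ$ as some $y_i$.

Each $Z_{y_i}$ is defined over a finite extension of $\bQ(\!(t)\!)$, which embeds in a field of complex Laurent series. If $Z_{y_i}$ is connected, Proposition~\ref{prop:zero} and Lemma~\ref{lem:bc} give $\pi_1(Z_{y_i})\simeq\widehat\pi_1(M_i)$ for a compact connected manifold $M_i$. These manifolds form our list.

\emph{Step 2: in mixed characteristic, the component through $x$ meets $V(I)$.} Assume that $K$ has mixed characteristic, with residue field $k$, and choose an embedding $W=W(k)\to K^\circ$ inducing the identity on $k$. Let $a_1,\dots,a_m$ generate $A$, and choose $w_i\in W$ with $|\phi(a_i)-w_i|<1$. Let $A'$ be the image of the map $W[[v_1,\dots,v_m]]\to K^\circ$ which sends $v_i$ to $\phi(a_i)-w_i$. This is a complete local domain, flat over $W$, and it contains $\phi(A)$. The map $\phi$ factors through $R'=A'[[\xi]]/(J)$.

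By hypothesis and base change, each $I^qR'/I^{q+1}R'$ is flat over $A'$. An element of $R'\setminus IR'$ acts on these modules through a non-zero element of the domain $A'$, hence injectively. As $R'$ is $I$-adically separated, such an element is a nonzerodivisor. It follows that \emph{every minimal prime of $R'$ is contained in $IR'$}.

Choose a minimal prime $\fq$ in the kernel of $R'\to K^\circ$, and put $D=R'/\fq$. This is a $W$-flat domain with $D/ID=A'$. So $\cS(D)$ has a classical point $o$ at which $I$ vanishes. The ideal $\fa D$ is non-zero, since it does not vanish at $x$. By Lemma~\ref{lem:conn}, the image of $\cS(D)\setminus V(\fa)$ in $\cM^\sm_\bQ$ is connected. It contains $x$.

\emph{Step 3: the rescaled limit.} The set $V(\fa)$ is nowhere dense in $\cS(D)$ and contains $o$. In an affinoid neighbourhood of $o$, choose an irreducible curve through $o$ which is not contained in $V(\fa)$. Normalising it and shrinking, we obtain a map $\gamma$ from a disc over a finite extension of $W[1/p]$ to $\cS(D)$, with $\gamma(0)=o$ and $\gamma^{-1}V(\fa)=\{0\}$. Define a seminorm $\eta$ on $R$ by
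\[
|a|_\eta=\exp\big(-\ord_0(\gamma^*a)\big).
\]
Since $I$ vanishes at $o$ and $\gamma^*\fa\neq0$, we have $\eta\in\cM^\sm$. Non-zero integers have order zero, so $\eta$ has residue characteristic zero. For non-zero classical points $\tau_j\to0$ of the disc, the power series expansion of $\gamma^*a$ gives
\[
\lim_{j\to\infty}\big|(\gamma^*a)(\tau_j)\big|^{-1/\log|\tau_j|}=|a|_\eta\qquad(a\in R).
\]
Thus $\eta$ is a limit of rescalings of the points $\gamma(\tau_j)$. Rescaling moves a point along a path in $\cM^\sm_\bQ$. Hence $\eta$ lies in the connected component of $x$.

\emph{Step 4: characteristic zero.} By Steps 1--3, if $K$ has characteristic zero then $x$ lies in the same connected component of $\cM^\sm_\bQ$ as some $y_i$. Theorem~\ref{thm:const} for the trivial group shows that $Z_{y_i}$ is connected. For arbitrary $G$, it shows that $\pi_1(X)$ and $\widehat\pi_1(M_i)$ have the same finite quotients. A profinite group with the same finite quotients as a finitely generated one is isomorphic to it \cite[\S3.2]{RZ}.

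\emph{Step 5: characteristic $p$.} Let $G$ be a finite quotient of $\pi_1(X)$. By Theorem~\ref{thm:const}(a) and Lemma~\ref{lem:M}(b), the non-empty set $\Omega_G$ contains a point of mixed characteristic. By Step~4, $G$ is a quotient of some $\widehat\pi_1(M_i)$. The finite quotients of $\pi_1(X)$ form a directed system and the list is finite, so a single $i$ works for all $G$. The sets of surjections $\widehat\pi_1(M_i)\to G$ are then finite and non-empty. An element of their inverse limit is a surjection $\widehat\pi_1(M_i)\to\pi_1(X)$.
\end{proof}

\subsection{Proof of the main theorem}\label{ss:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By noetherian induction, $H$ is a finite union of locally closed integral affine subschemes $\Spec A$, each of one of the following kinds.
\begin{enumerate}[(i)]
\item $A$ has positive characteristic.
\item No fibre of $\cZ$ over $\Spec A$ is non-empty and equidimensional.
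\item $A$ is smooth over $\bZ$, the fibres of $\cZ$ over $\Spec A$ have a common pure dimension, and the conclusion of Proposition~\ref{prop:hull} holds for $\cZ_A$.
\end{enumerate}
Let $p_0$ be an upper bound for the characteristics in (i). For each stratum of kind (iii), apply Theorem~\ref{thm:flat} to the family $\fZ$ of Proposition~\ref{prop:hull}, and collect the resulting manifolds in one list.

Let $X$ be as in the statement, with a model $\fX$ such that $\fX_k\simeq\cZ_h$. As $X$ is smooth and connected, $\fX_k$ is non-empty and equidimensional. Since also $p>p_0$, the point $h$ is given by a map $A\to k$ for a stratum of kind (iii). This map lifts to $K^\circ$, because $A$ is smooth over $\bZ$ and $K^\circ$ is henselian. By Proposition~\ref{prop:hull}(b), $\fX$ is a pull-back of $\fZ$, and Theorem~\ref{thm:flat} applies. Finally, the fundamental group of a compact manifold is finitely presented, and so is its profinite completion.
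\end{proof}

\begin{rmk}\label{rmk:small}
The bound on $p$ serves only to place $X$ in a family as in Theorem~\ref{thm:flat}. The ring $R=\bZ[[\xi]]/(\xi^2-p\xi)$ shows why the argument needs flatness. Here $I/I^2=\bZ/p$. Over $\bZ_p$, the component $\xi=p$ meets $\xi=0$ only in characteristic $p$, so the fibre at $\xi=p$ cannot be moved to residue characteristic zero within the family. Our method says nothing about such fibres, and for them the question of finite generation remains open.
\end{rmk}

\end{document}
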